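\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{top}}
\newcommand{\hhs}{h_{hs}}
\newcommand{\hyp}{\operatorname{hyp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{The lower growth rate of periodic orbits equals\\ the entropy for generic vector fields}
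\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $C^1$ generic vector field in any dimension, we prove that the lower exponential growth rate of periodic orbits is equal to the topological entropy, and that the entropy is approximated by horseshoes. This sharpens an inequality of Wu, Yang and Zhang for the upper growth rate. We also solve the Artin--Mazur problem for flows: for a $C^\infty$ dense set of vector fields the periodic orbits grow at most exponentially, at a rate bounded by the entropy.
\end{abstract}

\section{Introduction}

Bowen \cite{Bowen} identified the topological entropy of an Axiom A diffeomorphism with the exponential growth rate of its periodic points. For $C^{1+\alpha}$ diffeomorphisms, Katok \cite{Katok,KaH} approximated the entropy of any hyperbolic ergodic measure by horseshoes, and so bounded that rate from below. In the other direction, Artin and Mazur \cite{AM} found a dense set of maps whose isolated periodic points grow at most exponentially. Kaloshin \cite{Kal1} obtained a dense set of diffeomorphisms with this property and with only hyperbolic periodic points. He also showed \cite{Kal2} that the property is not generic.

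We study these questions for flows, with singularities allowed. Let $M$ be a closed smooth manifold of dimension $d\ge2$, and let $\cX^r(M)$ be the space of $C^r$ vector fields on $M$. Write $\varphi_t=\varphi_t^X$ for the flow of $X$, and $\htop(X)=\htop(\varphi_1)$. Let $N_T(X)$ be the number of periodic orbits of minimal period at most $T$, and put
$$\underline p(X)=\liminf_{T\to\infty}\frac1T\log(1+N_T(X)),\qquad
\overline p(X)=\limsup_{T\to\infty}\frac1T\log(1+N_T(X)).$$

Wu, Yang and Zhang \cite{WYZ} proved that $\overline p(X)\ge\htop(X)$ for generic $X\in\cX^1(M)$. (They weight each orbit by its period, which does not change these rates.) Call $X$ \emph{star} if the singularities and periodic orbits of all nearby fields are hyperbolic. For generic non-star fields they get $\overline p(X)=\infty$, by creating many orbits along a sequence of periods. This gives no comparison with the entropy at other periods. For star fields much more is now known. Pacifico, Yang, Yang and Zheng \cite{PYYZ} proved that, on an open and dense subset of them, $N_T$ is comparable to $e^{hT}/T$ whenever $h=\htop>0$. Outside the star class, the inequality of \cite{WYZ} is, to our knowledge, the best generic result in arbitrary dimension. We replace it by an equality.

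\begin{theoremalph}\label{Thm:A}
There is a residual set $\mathcal R\subset\cX^1(M)$ such that every $X\in\mathcal R$ satisfies
$$\liminf_{T\to\infty}\frac1T\log(1+N_T(X))=\htop(X).$$
\end{theoremalph}

So the entropy gives a lower bound at all large times, and no larger rate does. The lower limit cannot be replaced by a limit, since $\overline p=\infty$ for generic non-star fields. The two inequalities in Theorem~\ref{Thm:A} come from the next two results.

\begin{theoremalph}\label{Thm:B}
For every $X$ in a residual subset of $\cX^1(M)$, $\htop(X)$ is the supremum of the entropies of the horseshoes of $X$ (with $\sup\emptyset=0$).
\end{theoremalph}

Horseshoe approximation was known for star flows \cite{LSWW}. For generic diffeomorphisms, Buzzi, Crovisier and Fisher \cite{BCF} obtained it in the absence of a dominated splitting. Theorem~\ref{Thm:B} makes no assumption on domination or on Lyapunov exponents.

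\begin{theoremalph}\label{Thm:C}
There is a dense subset of $\cX^\infty(M)$, hence of every $\cX^r(M)$, consisting of fields $X$ whose singularities and periodic orbits are all hyperbolic and which satisfy
$$\overline p(X)\le\htop(X)<\infty.$$
\end{theoremalph}

Artin and Mazur asked whether at most exponential growth is dense among vector fields. Morales, Rego and Wen \cite{MRW} record this as open, and prove such growth on an open and dense subset of star flows. Theorem~\ref{Thm:C} answers the question.

There are two main difficulties. The entropy may be carried by measures with zero exponents. Also, a periodic orbit may be so close to a bifurcation that Yomdin's theory does not separate it from its neighbours. The proof is organized as follows.
\begin{itemize}
\item[---] Entropy is lower semicontinuous at generic points, as observed by Vetokhin \cite{Vet}. It therefore suffices to perturb smooth fields, for which Pesin theory is available (Section~\ref{Sec:reduction}).
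\item[---] We find exponentially many orbit segments that can all be closed by one perturbation (Section~\ref{Sec:closing}). This builds on the closing lemmas of Pugh \cite{Pugh}, Mai \cite{Mai} and Ma\~n\'e \cite{Mane}. The segments travel together for a small fraction of their length. There we add a weak homothety, in the manner of Franks \cite{Franks}. It makes the zero exponents negative and yields a horseshoe (Section~\ref{Sec:horseshoe}).
\item[---] We construct Gevrey fields whose periodic orbits are quantitatively hyperbolic (Section~\ref{Sec:few}). The induction on the period and the use of interpolation polynomials are adapted from Kaloshin and Hunt \cite{KH}, who obtained stretched exponential bounds for prevalent diffeomorphisms; see also \cite{Yom1}. To reach the entropy, we cut orbits into long blocks and combine B\'ezout's theorem, the tool of \cite{AM}, with Yomdin's theorem. Burguet \cite{Bur} used Yomdin's theory to count periodic points on surfaces with exponents away from zero.
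\end{itemize}
We do not know whether Theorems~\ref{Thm:A} and~\ref{Thm:B} hold for $C^r$ generic fields with $r>1$.

\section{Preliminaries}

Throughout, $m=d-1$, smooth means $C^\infty$, and $|\cdot|$ is the Euclidean norm.

\begin{Definition}
Let $k\ge2$ and $t>0$. A \emph{$(k,t)$-horseshoe} is a hyperbolic set without singularities which is the union of the orbits of a compact subset $K$ of a transverse disc, such that the first return map to $K$ is conjugate to the full shift on $k$ symbols, and the return time is continuous and less than $t$. Let $\hhs(X)$ be the supremum of $(\log k)/t$ over all $(k,t)$-horseshoes of $X$, or $0$ if there are none.
\end{Definition}

\begin{Lemma}\label{Lem:hs}
The function $\hhs$ is lower semicontinuous on $\cX^1(M)$. A $(k,t)$-horseshoe has entropy at least $(\log k)/t$, and $\hhs\le\min\{\underline p,\htop\}$.
\end{Lemma}
\begin{proof}
The Poincar\'e map near $K$ and its transition time depend continuously on $X$ in the $C^1$ topology. By the stability of hyperbolic sets \cite[\S18.2]{KaH}, nearby fields also have a $(k,t)$-horseshoe. The entropy bound follows from Abramov's formula. Finally, $N_{nt}(X)\ge k^n/n$ for all $n\ge1$.
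\end{proof}

\paragraph{Return maps.}
Let $X$ be smooth and let $\mu$ be an ergodic measure with $h_\mu(X)>0$. Take a flow box $[-a,a]\times[-3,3]^m$, with coordinates $(u,z)$ and $X=\partial_u$, centered at a regular point of the support of $\mu$. In the box, $\mu=du\times\tilde\nu$. Call a hyperplane $\{z_i=c\}$ \emph{good} if $\log|z_i-c|$ is $\tilde\nu$-integrable. By Fubini's theorem, almost every $c$ gives a good hyperplane.

Let $\Sigma\subset(-2,2)^m$ be an open box around $0$ bounded by good hyperplanes, placed in $\{u=0\}$. Let $F$ and $\tau$ be the first return map and the first return time to $\Sigma$. The normalized restriction $\nu$ of $\tilde\nu$ to $\Sigma$ is $F$-invariant, ergodic and non-atomic. Moreover $\bar\tau=\int\tau\,d\nu<\infty$, and $h_\nu(F)=\bar\tau\,h_\mu(X)$ by Abramov's formula.

Let $\xi$ be a partition of $\Sigma$ by finitely many good hyperplanes, and put $\xi^n=\bigvee_{i<n}F^{-i}\xi$. By taking $\xi$ fine, we can make $\bar h=h_\nu(F,\xi)$ as close to $h_\nu(F)$ as we wish. We always assume $\bar h>0$.

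\begin{Lemma}\label{Lem:realize}
For every $C^1$ neighborhood $\cU$ of $X$ there is $\delta_0>0$ with the following property. If $H-\id$ is smooth, compactly supported in $\Sigma$, and $|H-\id|,\|DH-I\|\le\delta_0$, then some smooth $Y\in\cU$ has first return map $F\circ H$ and return time $\tau\circ H$.
\end{Lemma}
\begin{proof}
Fix a smooth function $b:\RR\to[0,1]$ with $b(0)=0$, $b(a)=1$ and $b'$ supported in $(0,a)$. Put $H_u=\id+b(u)(H-\id)$. Take $Y=\partial_u+b'(u)\,\big((H-\id)\circ H_u^{-1}\big)\cdot\partial_z$ in the box and $Y=X$ elsewhere.
\end{proof}

The singularities of $X$ enter the proof of Theorem~\ref{Thm:B} only through the unbounded return time. The next lemma deals with it.

\begin{Lemma}\label{Lem:kappa}
There is a function $\kappa\ge1$ with $\log\kappa\in L^1(\nu)$ such that, for almost every $x$, the ball $B(x,1/\kappa(x))$ lies in one element of $\xi$, the maps $F,\tau$ are smooth on it, and there
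$$\|DF\|,\ \|(DF)^{-1}\|,\ \|D^2F\|,\ \|D\tau\|\le\kappa(x).$$
\end{Lemma}
\begin{proof}
Consider the points where the arc $\varphi_{[0,\tau(x)]}(x)$ crosses $\{0\}\times(-3,3)^m$. Let $b(x)$ be the minimum of $1$ and of their distances to the hyperplanes defining $\Sigma$ and $\xi$. These hyperplanes are good, so Kac's tower over $\Sigma$ gives $\log b\in L^1(\nu)$. Put $\kappa=Ce^{C\tau}/b$ with $C$ large. By Gronwall's inequality, if $|z-x|<1/\kappa(x)$, then the arc from $z$ stays within a small multiple of $b(x)$ of the arc from $x$. It therefore meets $\Sigma$ only at its two ends. So $F$ is the holonomy along the arc of $x$, and Gronwall's inequality gives the bounds.
\end{proof}

Put $\alpha=1+\int\log\kappa\,d\nu$. For almost every $x$ and all large $n$ we have $\prod_{i\le n}\kappa(F^ix)\le e^{\alpha n}$. Whenever this inequality holds, induction on $i$ gives
\begin{equation}\label{eq:lip}
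|z-x|<e^{-\alpha n}\ \Longrightarrow\ z\in\xi^n(x)\ \text{ and }\ |F^iz-F^ix|\le e^{\alpha n}|z-x|\quad(0\le i\le n).
\end{equation}

\begin{Lemma}\label{Lem:recurrence}
For every $\eps>0$ and almost every $x$, $\ \inf_{j\ne0}e^{\eps|j|}\,|F^jx-x|>0$.
\end{Lemma}
\begin{proof}
We may assume $\eps<\alpha$. Let $R_n(x)=\min\{j\ge n:F^jx\in\xi^n(x)\}$. Ornstein and Weiss \cite{OW} proved that $\frac1n\log R_n(x)\to\bar h$ almost everywhere. Suppose $|F^jx-x|<e^{-\eps j}$ with $j$ large. Then \eqref{eq:lip} gives $R_n(x)\le j$ for $n=\lfloor\eps j/\alpha\rfloor$. Since $\bar h>0$, this happens for only finitely many $j>0$. For $j<0$, apply the same argument to $-X$. Finally, almost no point is periodic.
\end{proof}

\paragraph{Three standard tools.}
Give $\RR^m=E^u\times E^{cs}$ the maximum of the Euclidean norms of the factors, and let $\BB$ be its closed unit ball.

\begin{Lemma}\label{Lem:shadow}
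Let $\eps>0$ and $\omega=(1-e^{-\eps})/4$. For $n\in\ZZ$, let $g_n=L_n+f_n:\BB\to\RR^m$, where $L_n=L_n^u\times L_n^{cs}$ is linear and
$$\|(L_n^u)^{-1}\|,\ \|L_n^{cs}\|\le e^{-\eps},\qquad \|f_n\|,\ \|Df_n\|\le\omega\ \text{ on }\BB.$$
Then there is a unique sequence $(v_n)$ in $\BB$ with $v_{n+1}=g_n(v_n)$, and it is uniformly hyperbolic. Changing the maps $g_n$ only for $|n|\ge k$ moves $v_0$ by at most $2(e^{-\eps}+\omega)^{k-1}$.
\end{Lemma}
\begin{proof}
The equations $v^{cs}_{n+1}=L_n^{cs}v_n^{cs}+f_n^{cs}(v_n)$ and $v_n^u=(L_n^u)^{-1}(v^u_{n+1}-f_n^u(v_n))$ define a contraction of $\BB^\ZZ$ with ratio $e^{-\eps}+\omega$. Each coordinate of the image depends only on itself and its two neighbours. This gives existence, uniqueness and the last assertion. The cone $\{|v^u|\ge|v^{cs}|\}$ is strictly invariant and expanded by $Dg_n$, and the complementary cone has the same properties backwards.
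\end{proof}

The contraction principle also gives the following form of the inverse function theorem, for finite-dimensional normed spaces.

\begin{Lemma}\label{Lem:IFT}
Let $L$ be an isomorphism with $\|L^{-1}\|\le K$. Let $\Psi$ be a $C^1$ map on $B(z,r)$ with $\|D\Psi-L\|\le1/(2K)$. Then $D\Psi$ is invertible and $\|\Psi(w)-\Psi(w')\|\ge\|w-w'\|/(2K)$. If $\|\Psi(z)\|<r/(2K)$, then $\Psi$ has a zero within $2K\|\Psi(z)\|$ of $z$.
\end{Lemma}

We use Yomdin's reparametrization theorem \cite{Yom2,Gromov} in the form used by Buzzi \cite{Buzzi}. \emph{Let $f$ be a smooth diffeomorphism of $M$ and $\eps>0$. There are $\rho_0,C>0$ such that every Bowen ball of length $n$ and radius $\rho_0$ is covered by the images of at most $Ce^{\eps n}$ maps $\psi:[0,1]^d\to M$ with $\|D(f^j\circ\psi)\|\le1$ for $0\le j\le n$.} Take $f=\varphi_1$, cover $M$ by Bowen balls, and cut $[0,1]^d$ into small cubes. This gives:

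\begin{Lemma}\label{Lem:Yomdin}
Let $X$ be smooth and $\eps>0$. There is $C$ such that, for all $T\ge1$ and $0<\rho<1$, $M$ is covered by at most $C\rho^{-d}e^{T(\htop(X)+\eps)}$ sets of diameter at most $\rho$ for the metric $d_T(x,y)=\max_{0\le t\le T}d(\varphi_tx,\varphi_ty)$.
\end{Lemma}

\section{The Reduction of Theorem \ref{Thm:A}}\label{Sec:reduction}

The following perturbation result is proved in Sections~\ref{Sec:closing} and~\ref{Sec:horseshoe}.

\begin{Theorem}\label{Thm:perturb}
Let $X$ be a smooth vector field, $\mu$ an ergodic measure, and $0<h<h_\mu(X)$. Every $C^1$ neighborhood $\cU$ of $X$ contains a smooth $Y$ with $\hhs(Y)>h$.
\end{Theorem}

By the variational principle, for every open set $\cU\subset\cX^1(M)$,
\begin{equation}\label{eq:sup}
\htop(Y)\le\sup_{\cU}\hhs\qquad\text{for all smooth }Y\in\cU.
\end{equation}

\subsection{Proof of Theorem \ref{Thm:B}}

Fix finite open covers $\mathcal C_k$ of $M$ with diameters tending to $0$. Let $h_k(X)$ be the entropy of $\varphi^X_1$ relative to $\mathcal C_k$, so that $\htop=\sup_kh_k$. We have $h_k=\inf_n\frac1n\log n_{k,n}$, where $n_{k,n}(X)$ is the least size of a subcover of $\bigvee_{i<n}\varphi_{-i}^X\mathcal C_k$. By compactness a subcover persists under small perturbations, so $h_k$ is upper semicontinuous.

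Let $\mathcal R_0$ be the set of common continuity points of $\hhs$ and of all the $h_k$. These functions are semicontinuous, so $\mathcal R_0$ is residual. Let $X\in\mathcal R_0$, and let $Y_n\to X$ be smooth. By \eqref{eq:sup} and the continuity of $\hhs$ at $X$,
$$h_k(X)=\lim_n h_k(Y_n)\le\limsup_n\htop(Y_n)\le\hhs(X).$$
With Lemma~\ref{Lem:hs} we conclude that
\begin{equation}\label{eq:lower}
\htop(X)=\hhs(X)\le\underline p(X)\qquad(X\in\mathcal R_0),
\end{equation}
and Theorem~\ref{Thm:B} follows. \qed

\subsection{Proof of Theorem \ref{Thm:A}}

We use Theorem~\ref{Thm:C}, which is proved in Section~\ref{Sec:few}. A similar Baire argument bounds lower growth rates of diffeomorphisms in \cite{LS}. Let $\mathcal O_n$ be the union over $T>n$ of the interiors of the sets
$$\{Z\in\cX^1(M):\ \log(1+N_T(Z))<T(\hhs(Z)+1/n)\}.$$
It is open. To see that it is dense, take $X\in\mathcal R_0$ and an arbitrarily small open neighborhood $\cU$ on which $|\hhs-\hhs(X)|<1/(3n)$. Choose $Y\in\cU$ as in Theorem~\ref{Thm:C}. By \eqref{eq:sup}, $\overline p(Y)\le\hhs(X)+1/(3n)$. So there is $T>n$, not a period of $Y$, with
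$$\log(1+N_T(Y))<T\big(\hhs(X)+2/(3n)\big).$$
The singularities and periodic orbits of $Y$ are hyperbolic, so $N_T$ is constant on a $C^1$ neighborhood of $Y$ (see the proof of the Kupka--Smale theorem in \cite{PdM}). Hence $Y\in\mathcal O_n$.

Every $X\in\mathcal R=\mathcal R_0\cap\bigcap_n\mathcal O_n$ satisfies $\underline p(X)\le\hhs(X)$. Together with \eqref{eq:lower}, this proves Theorem~\ref{Thm:A}. \qed

\section{A closing lemma with entropy control}\label{Sec:closing}

\subsection{The linear closing lemma}

The two lemmas below are a version of the linear algebra of Pugh and Mai \cite{Pugh,Mai}. We prove them because we need the exact form of the perturbation. A Euclidean norm is one that comes from a scalar product.

\begin{Lemma}\label{Lem:Pugh}
Let $|\cdot|_k$, $k\ge0$, be Euclidean norms on $\RR^m$, and let $\eps_1>0$. There are a Euclidean norm $\|\cdot\|$ and $N\ge1$ with the following property, where $\sigma_k=\min_{\|v\|=1}|v|_k$. Any two points $q,p$ are joined by a sequence $z_0=q,z_1,\dots,z_N=p$ such that
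$$\Big\|z_k-\frac{p+q}2\Big\|\le0.55\,\|p-q\|,\qquad |z_{k+1}-z_k|_k\le\eps_1\sigma_k\|p-q\|.$$
\end{Lemma}

\begin{proof}
We first prove the following by induction on the dimension.

\begin{Claim}
For any $\omega>0$ there are a Euclidean norm $\|\cdot\|$, an orthonormal basis $e_1,\dots,e_m$ for it, consecutive integer intervals $I_1<\dots<I_m$ starting at $0$, vectors $v_k$ and weights $t_k\ge0$ such that, for each $j$,
$$\sum_{k\in I_j}t_k=1,\qquad \|v_k-e_j\|<\omega,\qquad t_k|v_k|_k<\omega\sigma_k\quad(k\in I_j).$$
\end{Claim}

In dimension $0$ there is nothing to prove. Let $u_k$ minimize $|\cdot|_k$ on the standard unit sphere, and let $e$ be an accumulation point of $(u_k)$. Apply the induction hypothesis to $e^\perp$ with the quotient norms $|v|_k'=\min_t|v+te|_k$. We obtain $\|\cdot\|'$, $\sigma_k'$, $e_j$, $I_j$, $v_k'$ and $t_k$, for $j<m$. Choose $v_k\in v_k'+\RR e$ with $|v_k|_k=|v_k'|_k'$, and define
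$$\|v+te\|^2=(\|v\|')^2+\vartheta^2t^2\qquad(v\in e^\perp).$$
Let $\vartheta\to0$. For each of the finitely many $k$ already used, $\|v_k-e_j\|\to\|v_k'-e_j\|'$ and $1/\sigma_k=\max_{|w|_k=1}\|w\|\to1/\sigma'_k$. So we can fix $\vartheta>0$ for which the strict inequalities persist.

Put $e_m=e/\vartheta$. For infinitely many $k$, the vector $v_k=u_k/\vartheta$ satisfies $\|v_k-e_m\|<\omega$. By the choice of $u_k$, it also satisfies $|v_k|_k\le C\sigma_k$, with $C$ independent of $k$. Take $n>C/\omega$ such times beyond $I_{m-1}$, and give each the weight $1/n$. At the remaining times of $I_m$, put $t_k=0$ and $v_k=e_m$. This proves the claim.

The vector $w_j=\sum_{k\in I_j}t_kv_k$ is $\omega$-close to $e_j$. For small $\omega$ we can write $p-q=\sum_j a_jw_j$ with $|a_j|\le2\|p-q\|$. Put $z_{k+1}-z_k=a_jt_kv_k$ for $k\in I_j$. Each $z_k$ is within $O(\omega)\|p-q\|$ of the coordinate box, in the basis $(e_j)$, with opposite corners $q$ and $p$. That box lies in the ball with diameter $[q,p]$. So the lemma holds for $\omega$ small.
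\end{proof}

For this norm, put $\cB(p,q)=\{z:\|z-\frac{p+q}2\|\le0.6\,\|p-q\|\}$.

\begin{Lemma}\label{Lem:select}
Let $E\subset\RR^m$ be a finite set containing two distinct points $p_0,q_0$. There are distinct $p,q\in E$, within $\|\cdot\|$-distance $4\|p_0-q_0\|$ of $\{p_0,q_0\}$, such that $E\cap\cB(p,q)=\{p,q\}$.
\end{Lemma}
\begin{proof}
If $w\in\cB(p,q)$, the parallelogram law gives $\|w-p\|^2+\|w-q\|^2\le1.22\,\|p-q\|^2$. So $w$ is within $0.8\,\|p-q\|$ of $p$ or of $q$. Start from $p_0,q_0$. As long as the ball contains a third point $w\in E$, replace the pair by $w$ and the nearer of the two points. The process stops, and $\sum_{j\ge1}0.8^j=4$.
\end{proof}

\subsection{Pesin block of the return map}

We keep the notation $\Sigma,F,\tau,\nu,\xi,\kappa,\alpha$. Fix $\theta\in(0,1/2)$, $\eps_1>0$, and $\eps>0$ such that $4\eps$ is smaller than every positive Lyapunov exponent of $DF$.

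By Lemma~\ref{Lem:kappa}, the Oseledets--Pesin reduction theorem and the tempering kernel lemma \cite[Theorem S.2.10, Lemma S.2.12]{KaH} apply to $DF$. They give measurable linear isomorphisms $U(x):E^u\times E^{cs}\to\RR^m$ and a measurable function $\ell\ge1$ with the following properties almost everywhere. The map $L(x)=U(Fx)^{-1}DF(x)U(x)$ is block diagonal, and
\begin{equation}\label{eq:Pesin}
\begin{gathered}
\|L^u(x)^{-1}\|\le e^{-3\eps},\qquad\|L^{cs}(x)\|\le e^{\eps},\\
\|U(x)^{\pm1}\|,\ \kappa(x)\le\ell(x),\qquad\ell(F^{\pm1}x)\le e^\eps\ell(x).
\end{gathered}
\end{equation}
Here $E^u$ corresponds to the positive exponents, and $E^{cs}$ to the negative and zero ones.

By Lemma~\ref{Lem:recurrence} there is $c_1>0$ such that the set
$$\cA=\{x:\ |F^jx-x|\ge c_1e^{-\eps|j|}\text{ for all }j\ne0\}$$
has measure larger than $1/2$. Apply the theorems of Birkhoff, Shannon--McMillan--Breiman and Lusin. We get $c_0\ge1$ and a compact set $G\subset\cA$ of positive measure, along whose orbits all the preceding almost-everywhere statements hold, such that $U$ is continuous on $G$, $\ell\le c_0$ on $G$, and for $x\in G$, $n\ge c_0$,
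\begin{equation}\label{eq:G}
\begin{gathered}
\sum_{i<n}\tau(F^ix)\le n(\bar\tau+\eps),\qquad\prod_{i\le n}\kappa(F^ix)\le e^{\alpha n},\\
\nu(\xi^n(x))\le e^{-n(\bar h-\eps)},\qquad\#\{i<n:F^ix\in\cA\}\ge n/2.
\end{gathered}
\end{equation}

Fix $y\in G$ such that, as $s\to0$,
\begin{equation}\label{eq:y}
\nu(B(y,s)\setminus G)=o\big(\nu(B(y,s))\big),\qquad\nu(B(y,s))\ge s^{m+1}.
\end{equation}
Almost every point of $G$ qualifies, by Besicovitch's density theorem and because local dimensions in $\RR^m$ are at most $m$. Apply Lemma~\ref{Lem:Pugh} to the norms $|v|_k=|DF^k(y)v|$. This fixes $\|\cdot\|$, $N$, the numbers $\sigma_k$ and the balls $\cB(p,q)$. Choose $K_0\ge2$ so that, whenever $p_0,q_0\in B(y,s)$, the points given by Lemma~\ref{Lem:select} lie in $B(y,K_0s)$.

\subsection{Many orbit segments with the same ends}

\begin{Proposition}\label{Pro:family}
Put $\beta=\alpha\theta+20\eps$. For a sequence of radii $s\to0$ there are integers $P\to\infty$ and finite sets $W$ such that, for all $x,x'\in W$:
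\begin{enumerate}
\item $x,F^Px\in G\cap B(y,K_0s)$, and $F^nx\notin\cB(x,F^Px)$ for $0<n<P$;
\item $|x-x'|\le e^{-\beta P}$ and $|F^Px-F^Px'|\le e^{-\beta P}$;
\item the set $J=\{n:N\le n<\lfloor\theta P\rfloor,\ F^nx\in\cA\}$ does not depend on $x$, and $\#J\ge\theta P/3$;
\item if $x\ne x'$, then $\xi(F^nx)\ne\xi(F^nx')$ for some $N\le n<P$;
\item $\log\#W\ge P(\bar h-C_*(\theta+\eps))$, where $C_*$ depends only on $m$ and $\alpha$.
\end{enumerate}
\end{Proposition}

\begin{proof}
There are arbitrarily small $s$ with $\nu(B(y,K_0s))\le K_0^{m+2}\nu(B(y,s))$. Indeed, otherwise the measure of $B(y,K_0^{-j}s)$ would decay too fast for \eqref{eq:y}. Take such an $s$. Put $B=B(y,s)$, and let $R(x)$ be the first return time of $x\in B$ to $B$ under $F$.

By Kac's theorem, the set of $x\in B$ with $R(x)>4/\nu(B)$ has measure at most $\nu(B)/4$. The levels of Kac's tower over $B$ are disjoint. Hence the set of $x\in B$ with $F^ix\in B(y,K_0s)\setminus G$ for some $0\le i\le R(x)$ has measure at most $2\nu(B(y,K_0s)\setminus G)$. For small $s$ this is at most $\nu(B)/4$.

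Let $Z_P$ be the set of points satisfying item~1. For each remaining $x\in B$, apply Lemma~\ref{Lem:select} to $\{F^ix:0\le i\le R(x)\}$, with $p_0=x$ and $q_0=F^{R(x)}x$. It shows that $F^ix\in Z_P$ for some $i<R(x)$ and some $P\le4/\nu(B)$. Using the tower again, the union of these sets $Z_P$ has measure at least $\nu(B)/2$. So one of them satisfies
$$\nu(Z_P)\ge\nu(B)^2/8\ge s^{2m+2}/8.$$
For $x\in Z_P\subset\cA$ we have $c_1e^{-\eps P}\le|F^Px-x|\le2K_0s$. Therefore $P\to\infty$, and $\nu(Z_P)\ge c\,e^{-(2m+2)\eps P}$ with $c>0$ independent of $s$.

Cut $\Sigma$ into cubes of diameter $e^{-\beta P}$. Sort the points $x\in Z_P$ according to the cube containing $x$, the cube containing $F^Px$, and the set $J$. There are at most $Ce^{2m\beta P}2^{\theta P}$ classes. Take a class of largest measure, and let $W$ consist of one of its points in each element of $\xi^P$ that it meets.

Items 1 and 2 hold by construction. Items 3 and 5 follow from \eqref{eq:G} for large $P$. For small $s$, the ball $B(y,K_0s)$ lies in $\xi^N(y)$, and this gives item~4.
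\end{proof}

\section{Horseshoes by shadowing: proof of Theorem \ref{Thm:perturb}}\label{Sec:horseshoe}

\paragraph{The constants.}
Let $\delta_0$ be given by Lemma~\ref{Lem:realize}. Choose $\xi$ with $\bar h/\bar\tau>h$. This determines $\kappa$, $\alpha$ and $C_*$. Choose $\theta$, and then $\eps$, so small that Section~\ref{Sec:closing} applies and
\begin{equation}\label{eq:constants}
\frac{\bar h-C_*(\theta+\eps)}{\bar\tau+2\eps}>h,\qquad\frac{24\eps}\theta\le\delta_0.
\end{equation}
Put $\eps_1=\delta_0/600$, and take $s,P,W,J$ from Proposition~\ref{Pro:family}. From now on $s$ is small. The constants $c,C>0$ do not depend on $s$, and $o(1)$ refers to $s\to0$, uniformly in all other variables.

Fix $p\in W$, and put $q=F^Pp$ and $\rho=\|p-q\|$. Since $p\in\cA$, we have $\rho\ge ce^{-\eps P}$. By \eqref{eq:Pesin}, \eqref{eq:lip} and item~2 of Proposition~\ref{Pro:family}, every $x\in W$ satisfies
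\begin{equation}\label{eq:together}
\ell(F^nx)\le c_0e^{\eps P}\quad(0\le n\le P),\qquad|F^nx-F^np|\le e^{-20\eps P}\quad(0\le n\le\lfloor\theta P\rfloor).
\end{equation}

\paragraph{The supports of the perturbation.}
Let $z_0=q,\dots,z_N=p$ be given by Lemma~\ref{Lem:Pugh}. For $0\le k<N$, put
$$b_k=F^kz_k,\qquad u_k=F^kz_{k+1}-F^kz_k,\qquad B_k=B(b_k,\sigma_k\rho/100).$$
Write $2B_k$ for the concentric ball of twice the radius. On $B(y,Cs)$ we have $DF^k=DF^k(y)+o(1)$ for $k\le N$. Hence
$$|u_k|\le2\eps_1\sigma_k\rho,\qquad2B_k\subset F^k\{z:\|z-z_k\|\le0.03\rho\}\subset F^k\{z:\|z-\tfrac{p+q}2\|\le0.58\rho\}.$$
These balls are pairwise disjoint, because $y$ is not periodic.

Since $e^{-\beta P}=o(\rho)$, the ball $\{\|z-\frac{p+q}2\|\le0.58\rho\}$ lies in $\cB(x,F^Px)$ for every $x\in W$. If $F^nx\in2B_k$ with $N\le n<P$, then $F^{n-k}x\in\cB(x,F^Px)$, contrary to item~1. Thus
\begin{equation}\label{eq:avoid1}
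F^nx\notin2B_k\qquad(x\in W,\ 0\le k<N\le n<P).
\end{equation}

For $k\in J$, put $b_k=F^kp$ and $B_k=B(b_k,e^{-3\eps P})$. By \eqref{eq:together}, $B_k\subset\Sigma$. For $x\in W$ we have $F^kx\in\cA$, so $|F^nx-F^kx|\ge c_1e^{-\eps P}$ whenever $0\le n\le P$ and $n\ne k$. With \eqref{eq:together}, this gives
\begin{equation}\label{eq:avoid2}
F^nx\notin2B_k\qquad(x\in W,\ k\in J,\ 0\le n\le P,\ n\ne k).
\end{equation}
The balls $B_k$ with $k<N$ have radius at least $ce^{-\eps P}$. So \eqref{eq:avoid1} and \eqref{eq:avoid2}, applied to $x=p$, show that all the balls $B_k$, $k\in\{0,\dots,N-1\}\cup J$, are pairwise disjoint.

\paragraph{The perturbation.}
Let $\chi_k:\RR^m\to[0,1]$ be a smooth function supported in $B_k$ and equal to $1$ on $\frac12B_k$, with gradient at most $3$ divided by the radius of $B_k$. Put
$$\delta=\frac{2\eps P}{\#J}\le\frac{6\eps}\theta,\qquad
H(z)=z+\sum_{k<N}\chi_k(z)\,u_k-(1-e^{-\delta})\sum_{k\in J}\chi_k(z)\,(z-b_k).$$
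Then $\|DH-I\|\le\max\{600\eps_1,4\delta\}\le\delta_0$ and $|H-\id|=o(1)$. Lemma~\ref{Lem:realize} gives a smooth $Y\in\cU$ with return map $g=F\circ H$.

\paragraph{The charts.}
Define
$$r_0=e^{-10\eps P},\qquad r_{n+1}=e^{2\eps-\delta\mathbf 1_J(n)}\,r_n.$$
By the choice of $\delta$, we have $r_P=r_0$ and $e^{-12\eps P}\le r_n\le e^{-8\eps P}$. For $x\in W$ and $0\le n<P$, put
$$x_n=\begin{cases}b_n&(n<N),\\F^nx&(n\ge N),\end{cases}\qquad\quad\Theta_n^x(v)=x_n+r_nU(F^nx)\,v\quad(v\in\BB).$$
The set $\Theta_n^x(\BB)$ lies within $Ce^{-7\eps P}$ of $x_n$. By \eqref{eq:together}--\eqref{eq:avoid2}, on this set $H$ is
\begin{itemize}
\item the translation by $u_n$, if $n<N$;
\item the homothety of ratio $e^{-\delta}$ centered at $b_n$, if $n\in J$;
\item the identity, otherwise.
\end{itemize}
For $n\ge N$, this set and its image under $H$ lie within $Ce^{-7\eps P}$ of $F^nx$. In particular they lie in $B(F^nx,1/\kappa(F^nx))$.

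Given $x,x'\in W$, set $\Theta_P^x=\Theta_0^{x'}$ and $x_P=q$, and define $g_n=(\Theta_{n+1}^x)^{-1}\circ g\circ\Theta_n^x$ for $0\le n<P$.

\begin{Claim}
$\|g_n-e^{-2\eps}L(F^nx)\|_{C^1(\BB)}=o(1)$.
\end{Claim}

\begin{proof}
We first estimate the jump $|g(x_n)-x_{n+1}|$. For $n<N$ we have $g(x_n)=F^{n+1}z_{n+1}$. So the jump vanishes for $n<N-1$, and for $n=N-1$ it equals $|F^Np-F^Nx|\le e^{-20\eps P}$. For $n\in J$ it is at most $\kappa(F^nx)|F^nx-F^np|\le c_0e^{-19\eps P}$. For $n=P-1$ it equals $|F^Px-q|\le e^{-\beta P}$. In all other cases it vanishes. The linear part of $(\Theta_{n+1}^x)^{-1}$ has norm at most $c_0e^{13\eps P}$. Hence $g_n(0)=o(1)$.

The radii $r_n$ spread the effect of the homotheties evenly over all times. Indeed, for $n<P-1$,
$$Dg_n(v)=e^{-2\eps}\,U(F^{n+1}x)^{-1}\,DF(w)\,U(F^nx),\qquad w=H(\Theta_n^x(v)).$$
If $n\ge N$, Lemma~\ref{Lem:kappa} gives $\|DF(w)-DF(F^nx)\|\le Ce^{-6\eps P}$. The two outer matrices contribute a factor of at most $c_0^2e^{2\eps P}$, so the error is $o(1)$. If $n<N$, both $w$ and $F^nx$ tend to $F^ny$, and the outer matrices are bounded by $c_0e^{\eps N}$. The error is again $o(1)$.

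For $n=P-1$ the same formula holds, with the extra factor $U(x')^{-1}U(F^Px)$ on the left. This factor is $I+o(1)$, since $x'$ and $F^Px$ tend to $y$ within $G$. Moreover $L(F^{P-1}x)$ is bounded, because $\ell(F^{P-1}x)\le c_0e^\eps$. The claim follows.
\end{proof}

\paragraph{The horseshoe.}
By \eqref{eq:Pesin}, the maps $e^{-2\eps}L(F^nx)$ satisfy the hypothesis of Lemma~\ref{Lem:shadow}. Given $\mathbf x=(x^i)\in W^\ZZ$, apply that lemma to the concatenation of the maps $g_n$ associated with the pairs $(x^i,x^{i+1})$. We obtain a unique point $\pi(\mathbf x)$ such that
$$g^{iP+n}(\pi(\mathbf x))\in\Theta_n^{x^i}(\BB)\qquad(i\in\ZZ,\ 0\le n<P).$$
The map $\pi$ is continuous and intertwines the shift with $g^P$. For $N\le n<P$, the point $g^{iP+n}(\pi(\mathbf x))$ lies in $\xi(F^nx^i)$. So $\pi$ is injective, by item~4 of Proposition~\ref{Pro:family}.

Thus $K=\pi(W^\ZZ)$ is a hyperbolic set on which $g^P$ is conjugate to the full shift. We have $K\subset B_0$, and $g^nK\cap B_0=\emptyset$ for $0<n<P$. So $g^P$ is the first return map to $K$.

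It remains to bound the return time. For $w\in H(\Theta_n^x(\BB))$, the difference $|\tau(w)-\tau(F^nx)|$ is $o(1)$ if $n<N$, and at most $Ce^{-6\eps P}$ if $n\ge N$. By \eqref{eq:G}, the return time to $K$ is less than $P(\bar\tau+2\eps)$. Hence $Y$ has a $(\#W,P(\bar\tau+2\eps))$-horseshoe. Item~5 and \eqref{eq:constants} give $\hhs(Y)>h$. \qed

\section{Vector fields with few periodic orbits}\label{Sec:few}

Give $M$ a compatible real-analytic structure and fix a finite analytic atlas of relatively compact charts. Analytic fields are dense in $\cX^\infty(M)$ \cite{Grauert}, and having only hyperbolic singularities is an open and dense condition. So it suffices to approximate an analytic field $X_0$ with hyperbolic singularities. Call a field \emph{Gevrey} if $\|D^rX\|\le C^{r+1}r!^3$ for some $C$ and all $r$.

Choose a neighborhood of the singularities which contains no periodic orbit of any field $C^1$-close to $X_0$. Its complement is a compact set of regular points. So there are finitely many pairwise disjoint analytic flow boxes $[-a,a]\times\{|z|\le3\}$, with $X_0=\partial_u$, such that every periodic orbit of a field close to $X_0$ meets $\{u=0,\ |z|<1\}$ in one of them. (As in \cite{BW}, transverse discs are made disjoint by covering them with smaller discs and moving these along the flow.) Let $S_i=\{u=0,\ |z|<3\}$ be the section of the $i$-th box.

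A \emph{return} is a pair $(x,t)$ with $t>0$, such that $x$ and $\varphi_t(x)$ lie in the same $S_i$, $|x|<2$, and $\Delta=\varphi_t(x)-x$ satisfies $|\Delta|<1/2$. Let $R$ be the holonomy along this arc and $A=DR(x)$. The points $\varphi_{t'}(x)\in S_i$ with $0<t'<t$ are its \emph{intermediate crossings}. As in \cite{KH}, we measure hyperbolicity by
$$\hyp(A)=\min\{|(A-\zeta)v|:\ \zeta\in\mathbb C,\ v\in\mathbb C^m,\ |\zeta|=|v|=1\}.$$
This function is $1$-Lipschitz, and it is positive exactly when $A$ is hyperbolic. The identity $(A^l-\zeta)^{-1}=\sum_{\omega^l=\zeta}(l\omega^{l-1})^{-1}(A-\omega)^{-1}$ gives
\begin{equation}\label{eq:powers}
\hyp(A^l)\ge\hyp(A)\qquad(l\ge1).
\end{equation}

Theorem~\ref{Thm:C} follows at once from the next two propositions.

\begin{Proposition}\label{Pro:KS}
Arbitrarily $C^\infty$-close to $X_0$ there is a Gevrey field $X$, equal to $X_0$ outside the boxes, with the following property. For some $C$ and all $T\ge2$, every return with $|x|\le1$, $t\le T$ and $\Delta=0$ satisfies
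\begin{equation}\label{eq:KS}
\hyp(A)\ge\exp\big(-e^{C(\log T)^2}\big).
\end{equation}
\end{Proposition}

\begin{Proposition}\label{Pro:count}
Every field $X$ as in Proposition~\ref{Pro:KS} satisfies $\overline p(X)\le\htop(X)$.
\end{Proposition}

\subsection{Quantitative hyperbolicity: proof of Proposition \ref{Pro:KS}}

\paragraph{The induction.}
Say that a field has property $\mathsf P(T,\gamma,\varrho)$ if every return with $|x|\le\varrho$, $t\le T$ and $|\Delta|\le\gamma$ satisfies $\hyp(A)\ge\gamma$. Put
$$T_j=(3/2)^ja/2,\qquad\varrho_j=1+2^{-j-1}.$$
We construct fields $X_j$ with property $\mathsf P(T_j,\gamma_j,\varrho_j)$, where $\gamma_j=\gamma_{j-1}^{C_1T_{j-1}}$. The constant $C_1$ is large, and $\gamma_0>0$ is then taken as small as we wish. For $j=0$ the property is vacuous, since returns take time at least $a$. All the fields will stay in a fixed small $C^4$ neighborhood of $X_0$.

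Suppose that $X_{j-1}$ has been built, and write $T=T_{j-1}$, $\gamma=\gamma_{j-1}$. Constants $C$ are independent of $j$, $\gamma_0$ and $C_1$, and $b\lesssim b'$ means $b\le e^{CT}b'$. The ratio $\log(1/\gamma_j)/T_j$ increases with $j$. So for small $\gamma_0$, each factor $e^{CT}$ below is at most $\gamma^{-1/10}$.

We use Gronwall's inequality in the following form. For a return of time at most $2T$, the holonomy is defined on a ball of radius $\gtrsim1$, and $\|DR\|,\|(DR)^{-1}\|,\|D^2R\|\lesssim1$. If the initial point is moved, and the field is changed in the $C^1$ norm, by at most $w\le\gamma$, then the arc, $t$, $\Delta$ and $A$ change by $\lesssim w$. In particular,
\begin{equation}\label{eq:robust}
\|X'-X_{j-1}\|_{C^1}\le\gamma^2\ \Longrightarrow\ X'\text{ has property }\mathsf P(0.9T,\gamma/2,\varrho_{j-1}).
\end{equation}

\paragraph{The perturbations.}
Fix a cutoff $\chi$ supported in $\{|z|<3\}$ and equal to $1$ on $\{|z|\le5/2\}$, with $\|D^r\chi\|\le C^{r+1}r!^2$. Take $\beta_j\ge0$ of integral $1$, supported in $(\frac a{j+1},\frac aj)$, with $|\beta_j^{(r)}|\le(Cj^2)^{r+1}r!^2$.

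Let $\mathcal Q$ be the space of tuples $Q=(Q_i)$ of polynomial maps $\RR^m\to\RR^m$ of degree at most $4T/a+1$, one for each box. Let $|Q|$ be the Euclidean norm of the coefficients. Note that $\dim\mathcal Q\lesssim1$. Put
$$V_Q=\beta_j(u)\,\chi(z)\,Q_i(z)\cdot\partial_z\quad\text{in the $i$-th box},$$
and $V_Q=0$ outside the boxes. Since $j^{2r}\le e^{j^2}r!$ and $j^2\le CT$, there is a fixed $C_0$ with
\begin{equation}\label{eq:gevrey}
\sup_{r\ge0}\frac{\|D^rV_Q\|}{C_0^r\,r!^3}\lesssim|Q|.
\end{equation}

We shall take $X_j=X_{j-1}+V_Q$ with $|Q|\le\eta\le\gamma^{30}$. The earlier perturbations are supported in $\{u\ge a/j\}$, so $X_{j-1}=\partial_u$ for $u\le a/j$. Consequently, adding $V_Q$ has the effect of applying the time-one map of the field $\chi Q_i$ at each crossing of $S_i$. To first order in $Q$, this map is $\id+\chi Q_i$.

\paragraph{Returns with a close intermediate crossing.}
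Let $X_j=X_{j-1}+V_Q$ with any $|Q|\le\gamma^{30}$. Consider a return $(x,t)$ of $X_j$ with $|x|\le\varrho_j$, $t\le1.5T$ and $|\Delta|\le\gamma^4$. Suppose that it has an intermediate crossing within $\gamma^4$ of $x$. We show that $\hyp(A)\ge\gamma/4$.

The crossing cuts the arc into two returns. One of them, $(x',t')$, has $t'\le0.75T$, $|x'-x|\le\gamma^4$, and displacement at most $2\gamma^4$. Let $R'$ be its holonomy. By \eqref{eq:robust}, $\|(DR'(x')-I)^{-1}\|\le2/\gamma$. By Lemma~\ref{Lem:IFT}, $R'$ has exactly one fixed point $p$ in $B(x',\gamma^2)$, and $|p-x'|\le8\gamma^3$. Thus $\varphi_{t''}(p)=p$ for some $t''$ close to $t'$.

The point $R(p)$ lies on the orbit of $p$, so it is also fixed by $\varphi_{t''}$. It satisfies $|R(p)-x'|\lesssim\gamma^3$. Hence it is a fixed point of $R'$ in $B(x',\gamma^2)$, and so $R(p)=p$.

Therefore $DR(p)$ is a power of the derivative of the Poincar\'e map along one period of $p$. That period is at most $0.9T$, and $|p|\le\varrho_{j-1}$. By \eqref{eq:robust} and \eqref{eq:powers}, $\hyp(DR(p))\ge\gamma/2$. Since $\|A-DR(p)\|\lesssim\gamma^3$, we get $\hyp(A)\ge\gamma/4$.

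\paragraph{Simple returns.}
Call a return $(\bar x,\bar t)$ of $X_{j-1}$ \emph{simple} if $|\bar x|\le\varrho_j$, $\bar t\le2T$, $|\Delta|\le1/4$, and no intermediate crossing is within $\gamma^4/2$ of $\bar x$. For such a return and $|Q|\le\gamma^{30}$, let
$$\Psi(Q)=(\Delta,A)\in\RR^{m+m^2}$$
be the data of the continued return from $\bar x$ for $X_{j-1}+V_Q$. By \eqref{eq:gevrey} and Gronwall's inequality, $\|D^2\Psi\|\lesssim1$.

Let $y_1,\dots,y_k\in S_i$ be the intermediate crossings, so that $k\le2T/a$. Consider the tuples $Q$ whose only nonzero component is
$$Q_i(z)=\big(b+B(z-\bar x)\big)\prod_{l=1}^k\frac{|z-y_l|^2}{|\bar x-y_l|^2},$$
where $b$ is a vector and $B$ is a matrix. The $1$-jet of $Q_i$ vanishes at every $y_l$. So only the initial crossing contributes to the first variation, and
$$D\Psi(0)\,Q=\big(DR(\bar x)\,Q_i(\bar x),\ \ D^2R(\bar x)[Q_i(\bar x),\cdot\,]+DR(\bar x)\,DQ_i(\bar x)\big).$$
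The $1$-jet of $Q_i$ at $\bar x$ can be prescribed freely through $b$ and $B$, and $|\bar x-y_l|\ge\gamma^4/2$. It follows that $D\Psi(0)$ has a right inverse of norm at most
$$K=\gamma^{-C_2T},$$
for a constant $C_2$. We take $C_2T_0\ge10$, so that $K$ also exceeds every factor $e^{CT}$. Put $\eta=K^{-3}$ and $\gamma_j=K^{-C_3}$, where $C_3\ge3$ is chosen below and depends only on $m$. Thus $C_1=C_2C_3$.

\paragraph{Excluding parameters.}
Let
$$E=\{(\Delta,A):\ |\Delta|\le K\gamma_j,\ \|A\|\le K,\ \hyp(A)\le K\gamma_j\}.$$
For such an $A$, some $\zeta$ of modulus $1$ satisfies $|\det(A-\zeta)|\le(2K)^m\gamma_j$. So $A$ has an eigenvalue whose modulus is within $w=2K\gamma_j^{1/m}$ of $1$, and $w<1/2$ if $C_3$ is large. On each ray from the origin, the matrices with this property and with $\|A\|\le K$ lie in $m$ intervals of length at most $CKw$. Integrating in polar coordinates gives
$$\mathrm{Leb}(E)\le K^{C(m)}\gamma_j^{m+1/m},$$
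where $C(m)$ denotes constants depending only on $m$.

Slice the ball $\{|Q|\le\eta\}$ by affine spaces parallel to $(\ker D\Psi(0))^\perp$. On this ball $\|D\Psi-D\Psi(0)\|\le K\eta\le1/(2K)$. So on each slice, $|\Psi(Q)-\Psi(Q')|\ge|Q-Q'|/(2K)$. Hence $\Psi^{-1}(E)$ meets each slice in a set of measure at most $(2K)^{m+m^2}\mathrm{Leb}(E)$. The volumes of the unit balls of $\RR^{n-1}$ and $\RR^n$ have ratio at most $n$. By Fubini's theorem, the proportion of the ball on which $\Psi(Q)\in E$ is at most
$$(2K\dim\mathcal Q/\eta)^{m+m^2}\,\mathrm{Leb}(E)\le K^{C(m)}\gamma_j^{m+1/m}.$$

Choose a $\gamma_j$-dense set of $C\gamma_j^{-m}$ points in the discs $\{|z|\le\varrho_j\}\subset S_i$. At most $K\gamma_j^{-m}$ simple returns start from these points. Together they exclude a proportion at most $K^{C(m)}\gamma_j^{1/m}$, which is less than $1$ for $C_3$ large. So there is $Q$ with $|Q|\le\eta$ such that $\Psi(Q)\notin E$ for all these returns. Put $X_j=X_{j-1}+V_Q$.

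We check $\mathsf P(T_j,\gamma_j,\varrho_j)$. Let $(x,t)$ be a return of $X_j$ with $|x|\le\varrho_j$, $t\le T_j$ and $|\Delta|\le\gamma_j$. If it has an intermediate crossing within $\gamma^4$ of $x$, then $\hyp(A)\ge\gamma/4\ge\gamma_j$, as shown above. Otherwise, take a point $\bar x$ of the chosen set within $\gamma_j$ of $x$. The $X_{j-1}$-arc from $\bar x$ follows the $X_j$-arc from $x$ at distance $\lesssim\eta$, so it is a simple return. For this return, $\Psi(Q)$ differs from $(\Delta,A)$ by $\lesssim\gamma_j$. If $\hyp(A)<\gamma_j$, then $\Psi(Q)\in E$, a contradiction. The induction is complete.

\paragraph{The limit.}
By \eqref{eq:gevrey}, the fields $X_j$ converge to a Gevrey field $X$, and $X\to X_0$ in the $C^\infty$ topology as $\gamma_0\to0$. Also $\|X-X_j\|_{C^1}\le\gamma_j^2$. So \eqref{eq:robust} shows that $X$ has property $\mathsf P(0.9T_j,\gamma_j/2,1)$ for every $j$. The recursion gives
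$$\log(1/\gamma_j)=\log(1/\gamma_0)\prod_{l<j}C_1T_l\le e^{Cj^2}\log(1/\gamma_0).$$
Given $T\ge2$, the least $j$ with $0.9T_j\ge T$ is $O(\log T)$. This proves \eqref{eq:KS}. \qed

\subsection{Counting periodic orbits: proof of Proposition \ref{Pro:count}}

Fix $\eps>0$, let $T$ be large, and put
$$k=\lceil\sqrt T\,\rceil,\qquad\rho=e^{-T^{2/3}},\qquad K=\exp\big(e^{(\log T)^3}\big),\qquad r=\big\lceil e^{(\log T)^4}\big\rceil.$$
Constants now depend on $X$ and $\eps$, but not on $T$.

\paragraph{Derivatives of the flow.}
The flow of a Gevrey field is Gevrey \cite{Komatsu}, so the map $(x,u)\mapsto(\varphi_u(x),u)$ is Gevrey on $M\times[0,1]$. Suppose that $\|D^nf\|\le ba^{n-1}n!^3$ and $\|D^ng\|\le b'(a')^{n-1}n!^3$ for all $n\ge1$. Fa\`a di Bruno's formula then gives
$$\|D^n(f\circ g)\|\le bb'(a'+ab')^{n-1}n!^3.$$
To see this, compose the majorants $bx/(1-ax)$ and $b'x/(1-a'x)$, and use $l!\,n_1!\cdots n_l!\le(n_1+\dots+n_l)!$ for $n_i\ge1$. Iterating the above map $k+1$ times, we obtain, in charts,
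\begin{equation}\label{eq:flowgevrey}
\|D^n_{(x,u)}\varphi_u(x)\|\le e^{Ckn}\,n!^3\qquad(0\le u\le k+1,\ n\ge1).
\end{equation}

\paragraph{Classes of orbits.}
On each periodic orbit of period $t\le T$, choose a point $x_0$ in some $S_i$ with $|x_0|\le1$. By Lemma~\ref{Lem:Yomdin}, we can sort these orbits into at most
\begin{equation}\label{eq:classes}
CT\rho^{-d-1}e^{T(\htop(X)+\eps)}=e^{T(\htop(X)+\eps)+o(T)}
\end{equation}
classes, such that within a class the points $x_0$ lie in the same $S_i$ and are $\rho$-close for $d_T$, and the periods differ by at most $\rho$. It suffices to show that each class contains $e^{o(T)}$ orbits.

Represent an orbit by $Z=(x_0,x_1,\dots,x_{k-1},u)$, where $u=t/k$ and $x_l=\varphi_{lu}(x_0)$. Fix one orbit $\bar Z$ of the class, and a chart around each of its points $\bar x_l$, using the flow box for $\bar x_0$. We use the maximum of the norms of the components. All orbits of the class lie within $C\rho$ of $\bar Z$. Since $e^{Ck}\rho\to0$, the map
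$$\Phi(Z)=\big(\varphi_u(x_l)-x_{l+1}\big)_{l\in\ZZ/k\ZZ}$$
is well defined on $B(\bar Z,2C\rho)$. As $x_0$ is restricted to $S_i$, it has $kd$ variables and $kd$ components. Distinct orbits of the class give distinct zeros of $\Phi$.

\paragraph{Nondegeneracy.}
At such a zero, consider the linearized equations
$$D\varphi_u(x_l)v_l+wX(x_{l+1})-v_{l+1}=b_l\qquad(l\in\ZZ/k\ZZ),$$
with $v_0$ tangent to $S_i$ and $w\in\RR$. Composing them gives
$$D\varphi_t(x_0)v_0+kwX(x_0)-v_0=b,\qquad|b|\le e^{CT}\max_l|b_l|.$$
Project onto $S_i$ along $X(x_0)$. Then $(A-I)v_0$ is the projection of $b$, so $|v_0|\le C|b|/\hyp(A)$. The equations then determine $w$ and the other $v_l$, with a further loss of at most $e^{CT}$. By \eqref{eq:KS}, $\|D\Phi(Z)^{-1}\|\le K$. Also $\|D^2\Phi\|\le K$, by \eqref{eq:flowgevrey}. Lemma~\ref{Lem:IFT} now shows that these zeros are at least $K^{-2}/2$ apart.

\paragraph{B\'ezout's theorem.}
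Let $\Psi$ be the Taylor polynomial of $\Phi$ of degree $r$ at $\bar Z$. By \eqref{eq:flowgevrey}, on $B(\bar Z,2C\rho)$,
$$\|\Psi-\Phi\|_{C^1}\le\big(e^{Ck}r^3\rho\big)^r\le e^{-r}\le K^{-3}/16.$$
For each orbit $Z$ of the class, apply Lemma~\ref{Lem:IFT} to $\Psi$ on $B(Z,K^{-2}/4)$, with $L=D\Phi(Z)$. It gives a nondegenerate zero of $\Psi$ within $K^{-2}/8$ of $Z$. Different orbits give different zeros.

A system of $kd$ polynomial equations of degree at most $r$ in $kd$ unknowns has at most $r^{kd}$ nondegenerate solutions. So the class contains at most
$$r^{kd}=\exp\big(O(\sqrt T\,(\log T)^4)\big)=e^{o(T)}$$
orbits. With \eqref{eq:classes}, this gives $\overline p(X)\le\htop(X)+\eps$ for every $\eps>0$. \qed

\medskip
This proves Theorem~\ref{Thm:C}, and with it Theorem~\ref{Thm:A}.

\begin{thebibliography}{99}
\small
\bibitem{AM} M. Artin and B. Mazur, On periodic points, \emph{Ann. of Math.} 81 (1965), 82--99.
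\bibitem{Bowen} R. Bowen, Topological entropy and Axiom A, \emph{Proc. Sympos. Pure Math.} 14 (1970), 23--41.
\bibitem{BW} R. Bowen and P. Walters, Expansive one-parameter flows, \emph{J. Differential Equations} 12 (1972), 180--193.
\bibitem{Bur} D. Burguet, Periodic expansiveness of smooth surface diffeomorphisms and applications, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{Buzzi} J. Buzzi, Intrinsic ergodicity of smooth interval maps, \emph{Israel J. Math.} 100 (1997), 125--161.
\bibitem{BCF} J. Buzzi, S. Crovisier and T. Fisher, The entropy of $C^1$-diffeomorphisms without a dominated splitting, \emph{Trans. Amer. Math. Soc.} 370 (2018).
\bibitem{Franks} J. Franks, Necessary conditions for stability of diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 158 (1971), 301--308.
\bibitem{Grauert} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.
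\bibitem{Gromov} M. Gromov, Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146 (1987), 225--240.
\bibitem{Kal1} V. Kaloshin, An extension of the Artin--Mazur theorem, \emph{Ann. of Math.} 150 (1999), 729--741.
\bibitem{Kal2} V. Kaloshin, Generic diffeomorphisms with superexponential growth of number of periodic orbits, \emph{Comm. Math. Phys.} 211 (2000), 253--271.
\bibitem{KH} V. Kaloshin and B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007), 89--170; see also arXiv:math/0012224.
\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.
\bibitem{KaH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza, Cambridge Univ. Press, 1995.
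\bibitem{Komatsu} H. Komatsu, Ultradifferentiability of solutions of ordinary differential equations, \emph{Proc. Japan Acad. Ser. A} 56 (1980), 137--142.
\bibitem{LSWW} M. Li, Y. Shi, S. Wang and X. Wang, Measures of intermediate entropies for star vector fields, \emph{Israel J. Math.} 240 (2020).
\bibitem{LS} X. Li and K. Shinohara, Super exponential divergence of periodic points for $C^1$-generic partially hyperbolic homoclinic classes, arXiv:2102.00795.
\bibitem{Mai} J. Mai, A simpler proof of $C^1$ closing lemma, \emph{Sci. Sinica Ser. A} 29 (1986).
\bibitem{Mane} R. Ma\~n\'e, An ergodic closing lemma, \emph{Ann. of Math.} 116 (1982), 503--540.
\bibitem{MRW} C. A. Morales, E. Rego and X. Wen, At most exponential growth of periodic orbits for star flows, arXiv:2608.30119.
\bibitem{OW} D. Ornstein and B. Weiss, Entropy and data compression schemes, \emph{IEEE Trans. Inform. Theory} 39 (1993), 78--83.
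\bibitem{PYYZ} M. J. Pacifico, F. Yang, J. Yang and R. Zheng, Komuro expansivity and periodic orbit growth for multi-singular hyperbolic flows, arXiv:2608.02186.
\bibitem{PdM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical Systems}, Springer, 1982.
\bibitem{Pugh} C. Pugh, The closing lemma, \emph{Amer. J. Math.} 89 (1967), 956--1009.
\bibitem{Vet} A. N. Vetokhin, Typical property of the topological entropy of continuous mappings of compact sets, \emph{Differ. Equ.} 53 (2017).
\bibitem{WYZ} W. Wu, D. Yang and Y. Zhang, On the growth rate of periodic orbits for vector fields, \emph{Adv. Math.} 346 (2019), 170--193.
\bibitem{Yom1} Y. Yomdin, A quantitative version of the Kupka--Smale theorem, \emph{Ergodic Theory Dynam. Systems} 5 (1985), 449--472.
\bibitem{Yom2} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987), 285--300.
\end{thebibliography}

\end{document}
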